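\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Sph}{\on{Sph}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Lie}{\on{Lie}}
\newcommand{\Ss}{\on{SS}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
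\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\OO}{\mathbb O}
\newcommand{\cO}{\check{\mathbb O}}
\newcommand{\PP}{\mathbb P}
\newcommand{\us}{{\underline s}}
\newcommand{\at}[1]{#1\text{-}\mathrm{anti\text{-}temp}}

\title{Singular Support and the Arthur Filtration on Automorphic D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The derived Satake equivalence filters the category of D-modules on $\Bun_G$ by closed invariant subsets of the dual nilpotent cone. We describe every step of this filtration in terms of singular support, for every reductive group and for arbitrary D-modules. For special orbits the answer is given by Lusztig--Spaltenstein duality. This extends a theorem of F\ae rgeman to all orbits, proves a conjecture of F\ae rgeman--Raskin, and settles the singular support form of a conjecture of Lysenko. The non-special steps are detected by the local monodromy of Higgs fields, through Sommers duality.
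\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Geometric Langlands}

\subsubsection{}
We work over an algebraically closed field $k$ of characteristic $0$, with a connected reductive group $G$ and a smooth connected projective curve $X$. Write $\check G$ for the dual group and $\cN\subset\fg$, $\check\cN\subset\check\fg$ for the nilpotent cones. Nilpotent orbits are ordered by inclusion of closures.

The spectral side of the geometric Langlands equivalence \cite{AG,GLC}
\[
D(\Bun_G)\simeq \on{IndCoh}_{\check\cN}(\on{LocSys}_{\check G})
\]
is filtered by the subcategories $\on{IndCoh}_Z(\on{LocSys}_{\check G})$, where $Z\subset\check\cN$ is closed and invariant. The orbits in $\check\cN$ play the part of Arthur's $SL_2$ (see \cite{GLR}), so we call this the \emph{Arthur filtration}.

\subsubsection{}
The filtration also has an automorphic definition. Fix $x\in X$. Through derived Satake, $Z$ determines an ideal $\Sph_Z$ in the spherical Hecke category at $x$. Call $\cF\in D(\Bun_G)$ \emph{$Z$-anti-tempered} if $\Sph_Z\star\cF=0$, and let $D(\Bun_G)^{\at Z}$ be the category of such objects. It corresponds to the kernel of the projection onto $\on{IndCoh}_Z(\on{LocSys}_{\check G})$; compare \cite[\S12]{AG} and \cite[\S2.3]{F}. Our proofs do not use the geometric Langlands equivalence.

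\subsubsection{}
A point of $T^*\Bun_G$ is a Higgs bundle $(\cE,\phi)$. For $\Lambda\subset\fg$ closed, conical and invariant, let $D_\Lambda(\Bun_G)$ consist of the $\cF$ such that every Higgs field in the singular support $\Ss(\cF)$ takes values in $\Lambda$. The two ends of the Arthur filtration have been related to such categories.
\begin{itemize}
\item For $Z$ the irregular locus of $\check\cN$, F\ae rgeman \cite[Theorem A]{F} proved that $D(\Bun_G)^{\at Z}=D_{\mathfrak z(\fg)}(\Bun_G)$. The rank one case is due to Beraldo \cite{Ber}.
\item For $Z=0$, F\ae rgeman and Raskin \cite{FR2} conjectured that $D(\Bun_G)^{\at 0}=D_{\fg_{\rm irreg}}(\Bun_G)$. They obtained the inclusion $\supset$, and proved equality for sheaves with nilpotent singular support.
\end{itemize}
Lysenko \cite[Conjecture 2.2.2]{Lys} proposed an interpolation over the special orbits, modelled on Jiang's conjecture for automorphic forms.

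\subsection{Main results}

\subsubsection{Residues}\label{ss:res}
Let $K=k((t))$ be the local field at $x$. Trivialize $\cE$ on the formal disc, so that $\phi$ becomes a linear form on $\fg(K)$. Let $\bP\subset G(K)$ be a parahoric subgroup, with pro-unipotent radical $\bP^+$ and reductive quotient $L$. If $\phi$ annihilates $\Lie\bP^+$, it restricts to an element $e\in\fl^*\simeq\fl$. When this happens and $e$ is nilpotent, we call $(\bP,e)$ a \emph{residue} of $\phi$ at $x$.

A residue determines an orbit $d(\bP,e)\subset\check\cN$. Take the Springer representation of the Lusztig--Spaltenstein dual of $e$ inside $\fl$, and apply truncated induction from the Weyl group of $L$ to that of $G$. The result is the Springer representation of an orbit in $\check\fg$, and this orbit is $d(\bP,e)$. (The regular orbit corresponds to the trivial representation.) For $\bP=G(k[[t]])$ one recovers the usual duality $d$ between nilpotent orbits of $\fg$ and $\check\fg$. Every orbit in $\check\cN$ has the form $d(\bP,e)$.

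\begin{introthm}\label{t:A}
Let $Z\subset\check\cN$ be closed and invariant. An object $\cF\in D(\Bun_G)$ is $Z$-anti-tempered if and only if no Higgs field in $\Ss(\cF)$ has a residue $(\bP,e)$ at $x$ with $d(\bP,e)\subset Z$.
\end{introthm}

No coherence, holonomicity or boundedness is assumed. The next two theorems make the criterion explicit.

\subsubsection{Special orbits}
For a nonempty closed invariant $Y\subset\cN$, put
\[
\widetilde Y=\{\xi\in\fg \mid \overline{G\cdot k\xi}\cap\cN\subset Y\},\qquad
Z(Y)=\bigcup_{\OO\not\subset Y}\overline{d(\OO)},
\]
where $\OO$ runs over nilpotent orbits. The set $\widetilde Y$ is closed and conical, and $\widetilde Y\cap\cN=Y$.

\begin{introthm}\label{t:B}
We have $D(\Bun_G)^{\at{Z(Y)}}=D_{\widetilde Y}(\Bun_G)$.
\end{introthm}

\begin{rem}
For $Y=0$ we have $\widetilde Y=\mathfrak z(\fg)$ and $Z(Y)=\check\cN_{\rm irreg}$, so we recover \cite[Theorem A]{F}. For $Y=\cN_{\rm irreg}$ we have $\widetilde Y=\fg_{\rm irreg}$ and $Z(Y)=0$, which is the conjecture of \cite{FR2}.
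\end{rem}

\begin{rem}
Let $\OO$ be special and let $Y$ be the union of the orbits that are not $\geq\OO$. Then $Z(Y)=\overline{d(\OO)}$, so Theorem \ref{t:B} computes the kernel considered in Lysenko's conjecture. In terms of singular support, his prediction for the kernel allows only the special orbits strictly below $\OO$. We see that this is correct when every special orbit is comparable with $\OO$, and that in general the incomparable ones must be allowed as well.

Lysenko states his conjecture using Fourier coefficients, and conjectures separately that their vanishing is equivalent to the singular support condition. We do not address that comparison.
\end{rem}

\subsubsection{Non-special orbits}
Let $A(\OO)$ be the component group of the centralizer of $e\in\OO$ in the adjoint group. Sommers \cite{Som} extended $d$ to a surjection $(\OO,C)\mapsto d_S(\OO,C)$ onto the orbits in $\check\cN$, where $C$ is a conjugacy class in $A(\OO)$.

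A nilpotent Higgs field $\phi$ generically takes values in a single orbit $\OO_\phi$. Near $x$, write $\phi=\gamma\,dt/t$ with $\gamma\in\OO_\phi(K)$. Pulling back the equivariant $A(\OO_\phi)$-cover of $\OO_\phi$ along $\gamma$ gives a cover of the punctured disc. Let $C_x(\phi)$ be the class of its monodromy.

\begin{introthm}\label{t:C}
Let $\cF\in D_\cN(\Bun_G)$. Then $\cF$ is $Z$-anti-tempered if and only if $d_S(\OO_\phi,C_x(\phi))\not\subset Z$ for every Higgs field $\phi$ in $\Ss(\cF)$.
\end{introthm}

\begin{example}
Let $G=SO_5$ and let $Z$ be the closure of the minimal orbit of $\mathfrak{sp}_4$, which is not special. The subregular orbit of $\mathfrak{so}_5$ has $A(\OO)=\mathbb Z/2$. An object of $D_\cN(\Bun_G)$ is $Z$-anti-tempered exactly when its singular support contains no generically regular Higgs field, and no subregular one whose double cover ramifies at $x$.
\end{example}

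\subsubsection{Consequences}
Each side of these theorems inherits the evident properties of the other. The K\"unneth formula below was proved for $Y=Y'=0$ in \cite[Theorem B]{F}.

\begin{introcor}\label{c:D}
\leavevmode
\begin{enumerate}
\item[(a)] For every $Z$, the category $D(\Bun_G)^{\at Z}$ is stable under truncations and under subquotients in the heart.
\item[(b)] The category $D_{\widetilde Y}(\Bun_G)$ is compactly generated and depends only on the special orbits contained in $Y$.
\item[(c)] If $H$ is a second reductive group and $Y'$ is a nonempty closed invariant subset of its nilpotent cone, then
\[
\boxtimes: D_{\widetilde Y}(\Bun_G)\otimes D_{\widetilde{Y'}}(\Bun_H)\longrightarrow D_{\widetilde Y\times\widetilde{Y'}}(\Bun_G\times\Bun_H)
\]
is an equivalence.
\end{enumerate}
\end{introcor}

\subsubsection{Method}
We pass to Iwahori level at $x$ and test objects with projective functors. Bezrukavnikov's theorem on the cohomology of tilting modules \cite{Bez06} ties these functors to the Arthur filtration. Two microlocal statements tie them to singular support. The first computes exactly the union of the singular supports of the Hecke translates of $\cF$. The second compares singular support with primitive ideals, for arbitrary families of D-modules on a flag variety.

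The idea of introducing level structure at $x$ and appealing to the theory of primitive ideals comes from \cite{FR2}; see also \cite{DF}. The use of all parahorics and of Sommers duality follows the study of $p$-adic wavefront sets in \cite{BM,Ok,CMO}.

\subsection{Structure of the paper}
Section 2 fixes notation and states the results we quote. Section 3 expresses $Z$-anti-temperedness through projective functors. Section 4 contains the two microlocal statements and the proofs of the theorems.

\section{Preliminaries}

\subsection{Notation and conventions}

\subsubsection{}
Put $O=k[[t]]$. Reductive Lie algebras are identified with their duals by invariant forms. Let $\bI\subset G(O)$ be an Iwahori subgroup, $W$ the Weyl group, and $W_a$ the (non-extended) affine Weyl group.

The letter $J$ denotes a set of simple reflections of $W_a$ generating a finite group $W_J$. It determines a parahoric $\bP_J\supset\bI$ with reductive quotient $L_J$. Let $G(K)^\circ$ be the subgroup generated by the parahorics, and $\Gr^\circ$ the neutral component of $\Gr=G(K)/G(O)$. Every parahoric is $G(K)^\circ$-conjugate to a unique $\bP_J$, and we say it has \emph{type} $J$.

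\subsubsection{}
Let $\Bun^\infty$ classify $G$-bundles trivialized on the disc at $x$, and write $\Bun^H=\Bun^\infty/H$ for $H=\bP_J$ or $\bP_J^+$. We use the formalism of group actions on categories \cite{Ber17}. An object $\cF\in D(\Bun_G)$ defines a $G(K)$-equivariant functor
\[
D(\Gr)\to D(\Bun^\infty),\qquad A\mapsto A\star\cF,
\]
which sends the unit $\delta$ to $\cF$. It commutes with forgetful functors and with their right adjoints $\Av_*$.

Results quoted for constructible sheaves on $\Gr$ are transported to D-modules by the Riemann--Hilbert correspondence and change of the ground field.

\subsection{Sheaves and singular support}

\subsubsection{}
For a smooth scheme $S$ and $\cM\in D(S)$, let $\Ss(\cM)\subset T^*S(k)$ be the union of the characteristic varieties of the coherent submodules of all the $H^n(\cM)$. This set need not be closed. It is additive in short exact sequences and compatible with smooth pullback, so it is defined on smooth stacks. The objects with singular support in a given set are stable under shifts, colimits, truncations and subquotients. For a coherent module, every component of $\Ss$ is coisotropic \cite{Gab}.

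\subsubsection{}
A point of $T^*\Bun^H$ is a point of $\Bun^H$ together with a Higgs field on $X-x$ that annihilates $\Lie H$. Restricting the Higgs field to $\Lie\bP_J$ attaches to $\xi\in T^*\Bun^\bI$ a nilpotent orbit $\mu_J(\xi)\subset\fl_J$.

\subsection{Temperedness}

\subsubsection{}
Let $\mathsf S=\on{Sym}(\check\fg[-2])$. Derived Satake \cite{BF} is a monoidal equivalence between the constructible objects of $\Sph=D(\Gr)^{G(O)}$ and the $\check G$-equivariant perfect $\mathsf S$-modules. It sends the Satake sheaf $\cS_V$ to $V\otimes\mathsf S$. Thus a constructible $A$ has a \emph{support} in $\check\fg$, namely that of the $\mathsf S$-module
\[
\bigoplus_{V\text{ irreducible}}\on{Ext}^\bullet_{\Sph}(\cS_V,A)\otimes V .
\]
The whole category $\Sph$ is that of equivariant modules supported on $\check\cN$ \cite[\S12]{AG}. The ideal $\Sph_Z$ consists of those supported on $Z$, and is generated by its constructible objects.

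Local cohomology gives a triangle $\mathbf 1_Z\to\delta\to E_Z$ with $\mathbf 1_Z\in\Sph_Z$ and $\Sph_Z\star E_Z=0$. The functor $E_Z\star-$ is left adjoint to the inclusion of $D(\Bun_G)^{\at Z}$. We have $\Sph_Z\star\Sph_{Z'}\subset\Sph_{Z\cap Z'}$.

\begin{lem}\label{l:gen}
Let $A$ be constructible with support $Z\subset\check\cN$. Then $\cF$ is $Z$-anti-tempered if and only if $A\star\cF=0$. In particular, $\cF$ is $(Z\cup Z')$-anti-tempered if and only if it is both $Z$- and $Z'$-anti-tempered.
\end{lem}

\begin{proof}
It suffices to show that the compact objects $\cS_V\star A$ generate $\Sph_Z$. If $N\in\Sph_Z$ is right orthogonal to them, then $A^\vee\otimes_{\mathsf S}N=0$. Forget the equivariance. By the Hopkins--Neeman theorem for $\mathsf S$ \cite[\S5]{BIK}, the thick subcategory generated by $A^\vee$ contains the Koszul complex on homogeneous equations of $Z$. So this complex annihilates $N$. The equations act locally nilpotently on $H^\bullet(N)$, whence $N=0$. For the last claim, take a direct sum of objects with supports $Z$ and $Z'$.
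\end{proof}

\begin{lem}\label{l:point}
The category $D(\Bun_G)^{\at Z}$ does not depend on $x$.
\end{lem}

\begin{proof}
An object of $\Sph$ that is equivariant for the automorphisms of the disc spreads out over $X$ to a quasi-ULA object, and the kernel of its action at $x$ is then independent of $x$ \cite[\S2.2]{FR1}. Take a constructible $A$ with support $Z$. It is equivariant for the pro-unipotent part of the automorphism group and unipotently monodromic for loop rotation. Its average is therefore the fibre of a nilpotent endomorphism of $A$, so it has the same kernel as $A$. Now apply Lemma \ref{l:gen}.
\end{proof}

\subsection{Cells and duality}

\subsubsection{}\label{ss:cells}
In $\mathbb Z[W_J]$ or $\mathbb Z[W_a]$, let $C_w=\sum_yP_{y,w}(1)\,y$ be the Kazhdan--Lusztig basis. Then $C_s=1+s$, and the structure constants are nonnegative. Write $y\preceq w$ if $C_y$ occurs in some $C_aC_wC_b$, so that the identity is the largest element. The equivalence classes are the two-sided cells, and they are stable under inversion.

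For $w\in W_J$, let $L(w)$ be the simple $\fl_J$-module of highest weight $w\cdot0$. The associated variety of its annihilator is the closure of an orbit $\OO_w\subset\fl_J$ \cite{Jos}. We quote two results.
\begin{enumerate}
\item[(C1)] The map $w\mapsto\OO_w$ is a bijection from the cells of $W_J$ to the special orbits of $\fl_J$, and $y\preceq w$ if and only if $\OO_y\geq\OO_w$. The Springer representation of the Lusztig--Spaltenstein dual of $\OO_w$ is the special representation of the cell of $w$. See \cite{BV,Geck}.
\item[(C2)] There is a bijection $w\mapsto\cO_w$ from the cells of $W_a$ to the orbits in $\check\cN$. Every cell meets some $W_J$, and $\cO_w=d(\bP_J,\OO_w)$ for $w\in W_J$ \cite[Theorem 4.8 and \S6]{Lus}. If $y\preceq w$, then $\cO_y\leq\cO_w$ \cite[Theorem 4]{Bez09}.
\end{enumerate}
Every orbit $\OO$ of $\fl_J$ lies below a smallest special orbit $\OO^{\rm sp}$, which has the same dual. Hence $d(\bP_J,\OO)=d(\bP_J,\OO^{\rm sp})$, and $d(\bP_J,-)$ reverses the order. We also recall that $\cO\leq d(\OO)$ if and only if $\OO\leq d(\cO)$.

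\subsubsection{}\label{ss:MP}
Parahoric subalgebras depend only on the adjoint group, which we use in this paragraph. Let $y$ be a rational cocharacter and choose $m$ with $my$ integral. Let $\tau^m=t$, let $\zeta$ be a primitive $m$-th root of unity, and put $s=(my)(\zeta)$. For $\phi=\gamma\,dt/t$ set
\[
\gamma_y=\Ad\big((my)(\tau)\big)\gamma\in\fg((\tau)),\qquad\text{so that}\qquad \gamma_y(\zeta\tau)=\Ad(s)\gamma_y(\tau).
\]
The parahoric $\bP_y$ attached to $y$ has reductive quotient with Lie algebra $\fg^s$. The form $\phi$ annihilates $\Lie\bP_y^+$ if and only if $\gamma_y\in\fg[[\tau]]$, and its restriction to $\fg^s$ is then $\gamma_y(0)$. Every parahoric is conjugate to some $\bP_y$. We quote from \cite[\S\S6--7]{Som} and \cite{Ach}:
\begin{enumerate}
\item[(C3)] The orbit $d(\bP_y,e)$ depends only on $\OO=G\cdot e$ and on the class $C$ of $s$ in $A(\OO)$. This defines $d_S(\OO,C)$, and $d_S(\OO,1)=d(\OO)$. Every orbit $\cO$ equals $d_S(d(\cO),C)$ for some $C$.
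\end{enumerate}
Replacing $s$ by another generator of the group it generates does not change $\fg^s$. So the choice of a generator of inertia in the definition of $C_x(\phi)$ does not affect $d_S$.

\subsection{Projective functors}

\subsubsection{}\label{ss:proj}
Let $L=L_J$, with Borel subgroup $B$, unipotent radical $N\subset B$ and flag variety $\cB$. Let $U_0$ be the quotient of $U(\fl)$ by the central character of the trivial module. Let $\fl\text{-mod}_{\hat0}$ be the derived category of modules with this generalized central character. Its \emph{projective endofunctors} are the direct summands of the functors $M\mapsto\on{pr}_0(V\otimes M)$, with $V$ a finite-dimensional representation. We recall the following from \cite{BG,Jan} and the Kazhdan--Lusztig conjecture.

The indecomposable projective functors $\theta_w$ are indexed by $w\in W_J$. They are exact and compose like the $C_w$. Each is a summand of a product of the self-adjoint wall-crossing functors $\theta_s$. Moreover:
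\begin{enumerate}
\item[(C4)] If $\theta_wL(y)\neq0$, then $y\preceq w$. For every $y$ there is a $w$ in the cell of $y$ with $\theta_wL(y)\neq0$. Every prime ideal of $U_0$ is the annihilator of some $L(y)$.
\end{enumerate}

\subsubsection{}\label{ss:theta}
For a category $\cC$ with an $L$-action, let $\cC^{\rm mon}\subset\cC^N$ be the subcategory generated by $\cC^B$. Localization is an $L$-equivariant equivalence $D(L)^{\rm mon}\simeq\fl\text{-mod}_{\hat0}$ \cite{BeG}, and therefore
\[
\cC^{\rm mon}\simeq\fl\text{-mod}_{\hat0}\underset{D(L)}\otimes\cC .
\]
Projective functors are given by Harish-Chandra bimodules, so they are $L$-equivariant. Thus $\theta_w$ acts on every $\cC^{\rm mon}$ and commutes with all continuous $L$-equivariant functors. The $\theta_s$ remain self-adjoint. For $\cM\in\cC^B$, the notation $\theta_w\cM$ includes the forgetful functor to $\cC^{\rm mon}$.

If $\cC$ has a $G(K)$-action, we apply this to $\cC^{\bP_J^+}$. We get functors $\theta_w$, $w\in W_J$, on the subcategory of $\cC^{\bI^+}$ generated by $\cC^\bI$, and this subcategory does not depend on $J$. For $\cC=D(\Gr^\circ)$ it is all of $\cC^{\bI^+}$. We have
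\[
\theta_w(A\star\cF)=\theta_w(A)\star\cF .
\]
For a word $\us=(s_1,\dots,s_n)$ in the simple reflections of $W_a$, put $\theta_\us=\theta_{s_1}\cdots\theta_{s_n}$, where $\theta_s$ is formed with $J=\{s\}$.

\section{Anti-Tempered Objects}

\subsection{Key proposition}

\subsubsection{}
Let $\pi_s:\Bun^\bI\to\Bun^{\bP_{\{s\}}}$ be the $\PP^1$-bundle attached to a simple reflection $s$. For $\cF\in D(\Bun_G)$, let $\cF_\emptyset$ be its pullback to $\Bun^\bI$, and put
\[
\cF_\us=\pi_{s_1}^!\pi_{s_1*}\cdots\pi_{s_n}^!\pi_{s_n*}\cF_\emptyset .
\]
Up to shift, $\cF_\us=\delta_\us\star\cF$, where $\delta_\us$ is the Bott--Samelson object on $\Gr^\circ$. The objects $\delta_\us$ generate $D(\Gr^\circ)^{\bI^+}$.

\begin{prop}\label{p:key}
Let $w\in W_J$. Then $\cF$ is $\overline{\cO}_w$-anti-tempered if and only if $\theta_w\cF_\us=0$ for all words $\us$.
\end{prop}

\subsection{Tilting sheaves}

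\subsubsection{}
The $\bI$-orbits on $\Gr^\circ$ are indexed by the $v\in W_a$ that are minimal in $vW$. Let $\Delta_v$, $\nabla_v$ and $T_v$ be the standard, costandard and indecomposable tilting objects. The $T_v$ generate $D(\Gr^\circ)^{\bI^+}$.

Identify the Grothendieck group with $\mathbb Z[W_a]\otimes_{\mathbb Z[W]}\on{sgn}$ by $[\nabla_v]=v\otimes1$. Then $[T_v]=C_v\otimes1$, and $C_v\otimes1=0$ if $v$ is not minimal \cite{Soe,Yun}. A tilting object is determined by its class.

\begin{lem}\label{l:tilt}
For $w\in W_J$, the functor $\theta_w$ preserves tilting objects and acts on their classes by $C_w$.
\end{lem}

\begin{proof}
By \S\ref{ss:proj} it suffices to treat $w=s\in J$. The $\bP_J^+$-equivariant D-modules on a $\bP_J$-orbit are the D-modules on a partial flag variety of $L_J$. There $\theta_s$ is the usual wall-crossing functor on parabolic category $\mathcal O$, and the costandard objects are the dual parabolic Verma modules. Also $\theta_s$ commutes with $*$-extension from the orbit. Hence $\theta_s\nabla_v$ is zero if $svW=vW$, and is an extension of $\nabla_v$ and $\nabla_{sv}$ otherwise. This gives the action on classes.

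By self-adjointness, $\theta_s\Delta_u$ is compact and $\on{Ext}^\bullet(\theta_s\Delta_u,\nabla_v)=\on{Ext}^\bullet(\Delta_u,\theta_s\nabla_v)$ lies in degree $0$. So $\theta_s\Delta_u$ has a standard filtration.
\end{proof}

Write $\Av_*$ for the averaging from $\bI^+$ to $G(O)$. The next lemma restates a theorem of Bezrukavnikov.

\begin{lem}\label{l:supp}
The support of $\Av_*T_v$ is contained in $\overline{\cO}_v$. Every cell of $W_a$ contains a $v$ for which equality holds.
\end{lem}

\begin{proof}
By adjunction, the $\mathsf S$-module attached to $\Av_*T_v$ is
\[
H(T_v)=\bigoplus_V\on{Ext}^\bullet_{D(\Gr)}(\cS_V,T_v)\otimes V .
\]
Only representations of $\check G_{\rm ad}$ contribute. The action of $\mathsf S$ factors through the algebra $H(\delta)$, and $\mathsf S\to H(\delta)$ is surjective because the costalks of $\cS_V$ satisfy parity vanishing.

By \cite{ABG}, the heart of $D(\Gr^\circ)^{\bI^+}$ is, on objects of finite length, the principal block of the quantum group of $\check\fg$ at a root of unity. This equivalence matches the highest weight structures, and it matches convolution with $\cS_V$ with tensoring by the Frobenius pullback of $V$. So $H(T_v)$ is the cohomology of the small quantum group with coefficients in the corresponding tilting module, as a module over $H(\delta)\simeq k[\check\cN]$. A graded equivariant surjection $\mathsf S\to k[\check\cN]$ is unique up to a nonzero scalar on each simple factor, so the two notions of support agree.

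By \cite[\S3.2]{Bez06}, this cohomology vanishes unless $v$ is minimal in $WvW$, and in that case its support is $\overline{\cO}_v$. Every cell contains such an element \cite{LX}.
\end{proof}

\subsection{Proof of Proposition \ref{p:key}}
We show that each of the two conditions is equivalent to
\begin{equation}\tag{$*$}
T_v\star\cF=0\quad\text{for all }v\preceq w .
\end{equation}
The use of cells to organize tilting objects into ideals goes back to \cite{Ost}.

\emph{Step 1.} The vanishing of all the $\theta_w\cF_\us$ means that $\theta_w(A)\star\cF=0$ for all $A\in D(\Gr^\circ)^{\bI^+}$. By Lemma \ref{l:tilt}, $\theta_wT_u$ is a sum of objects $T_v$ with $v\preceq w$, so this follows from $(*)$. Conversely, if $v\preceq w$, then $T_v$ is a summand of $\theta_{\underline a}\theta_w\theta_{\underline b}\delta$ for some words $\underline a,\underline b$. Hence $T_v\star\cF$ is a summand of $\theta_{\underline a}\big(\theta_w(\theta_{\underline b}\delta)\star\cF\big)=0$.

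\emph{Step 2.} Assume $(*)$. Choose $v$ in the cell of $w$ such that $\Av_*T_v$ has support $\overline{\cO}_w$. Then $(\Av_*T_v)\star\cF=\Av_*(T_v\star\cF)=0$, and Lemma \ref{l:gen} shows that $\cF$ is $\overline{\cO}_w$-anti-tempered.

\emph{Step 3.} Assume that $\cF$ is $\overline{\cO}_w$-anti-tempered, and let $v\preceq w$. Choose $\us$ such that $T_v$ is a summand of $\theta_\us\delta$, and let $\us'$ be the reversed word. By adjunction,
\[
\Hom\big(\theta_\us\delta\star\cF,\;T_v\star\cF\big)=\Hom\big(\cF,\;\Av_*(\theta_{\us'}T_v)\star\cF\big).
\]
The object $\theta_{\us'}T_v$ is a sum of objects $T_u$ with $u\preceq w$. By Lemma \ref{l:supp} and (C2), its average is supported in $\overline{\cO}_w$, so the right side vanishes. Since $T_v\star\cF$ is a summand of $\theta_\us\delta\star\cF$, its identity map is zero. \qed

\section{Proofs}

\subsection{The singular support of Hecke translates}

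\subsubsection{}
Let $S$ be a smooth affine scheme and $\pi:\PP^1\times S\to S$ the projection. For $\xi\in T^*S$, let $\ell_\xi=\PP^1\times\{\xi\}$ be the line of covectors on $\PP^1\times S$ pulled back from $\xi$. For coherent modules, the next lemma is a case of Kashiwara's theorem on microlocally finite direct images; a related statement is used in \cite{AGKRRV}. We need it for all objects, so we give a proof.

\begin{lem}\label{l:line}
Let $\cM\in D(\PP^1\times S)$. Then $\ell_\xi$ meets $\Ss(\cM)$ if and only if $\ell_\xi\subset\Ss(\cM)$ or $\xi\in\Ss(\pi_*\cM)$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\cM$ be a coherent module with a good filtration, and put $\Lambda=\Ss(\cM)$. Let $i$ be the inclusion of the hypersurface $H=\PP^1\times T^*S$ in the cotangent bundle, and let $q:H\to T^*S$ be the projection. The filtered \v Cech--de Rham complex gives a spectral sequence of coherent sheaves on $T^*S$. It starts from the cohomology of $Rq_*(Li^*\gr\cM\otimes\Omega^1_{\PP^1})$ and ends, after finitely many pages, at $\gr H^\bullet(\pi_*\cM)$ for good filtrations. In particular $\Ss(\pi_*\cM)\subset q(\Lambda\cap H)$. Since $\pi_*$ is continuous and has amplitude $[-1,1]$, the ``if'' direction follows for all $\cM$.

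\emph{Step 2.} Keep $\cM$ coherent, and suppose that $\Lambda\cap\ell_\xi$ is finite and nonempty. Then $q|_{\Lambda\cap H}$ is finite over a neighbourhood of $\xi$. Let $\zeta$ be the generic point of a component of $q(\Lambda\cap H)$ through $\xi$. Each point $\eta\in\Lambda\cap H$ over $\zeta$ is a generic point of $\Lambda\cap H$.

A coisotropic subvariety of $H$ is a union of fibres of $q$. So no component of $\Lambda$ through $\eta$ lies in $H$. Hence $(\gr\cM)_\eta$ has dimension one, and a local equation $f$ of $H$ is a parameter for it. Therefore
\[
\on{length}\big(\on{coker}(f\mid(\gr\cM)_\eta)\big)-\on{length}\big(\ker(f\mid(\gr\cM)_\eta)\big)>0 .
\]
It follows that the first page has nonzero Euler characteristic at $\zeta$. So does the last page, and $\xi\in\Ss(\pi_*\cM)$.

\emph{Step 3.} Let $\cM$ be arbitrary, and suppose that $\ell_\xi$ meets $\Ss(\cM)$ but is not contained in it. Call a D-module on $S$ \emph{negligible} if $\xi$ is not in its singular support.

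The functors $H^{-1}\pi_*$ and $H^1\pi_*$ are the right and left adjoints of $\cM_0\mapsto\mathcal O_{\PP^1}\boxtimes\cM_0$. Under localization for $\mathfrak{sl}_2$, they become invariants and coinvariants. So for any module $\cM'$, the modules $\mathcal O_{\PP^1}\boxtimes H^{\pm1}\pi_*\cM'$ are subquotients of $\cM'$. If $\cM'$ is a subquotient of some $H^n(\cM)$, it follows that $H^{\pm1}\pi_*\cM'$ are negligible.

Modulo negligible modules, $H^0\pi_*$ is therefore exact on such subquotients, and $H^n(\pi_*\cM)$ agrees with $H^0\pi_*H^n(\cM)$. Now apply Step 2 to a coherent submodule of some $H^n(\cM)$ whose singular support meets $\ell_\xi$.
\end{proof}

\subsubsection{}
Let $(\cE,\phi)\in T^*\Bun_G$, with $\cE$ trivialized on the disc. If $g\in G(K)^\circ$ and $\phi$ annihilates $\Lie(g\bI g^{-1})$, then regluing $\cE$ by $g$ gives a point of $T^*\Bun^\bI$ with the same Higgs field on $X-x$. We call this point a \emph{modification} of $(\cE,\phi)$.

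\begin{prop}\label{p:sat}
The union $\bigcup_\us\Ss(\cF_\us)$ is the set of all modifications of points of $\Ss(\cF)$. Consequently, the values of $\mu_J$ on this union are exactly the residues of type $J$ of the Higgs fields in $\Ss(\cF)$.
\end{prop}

\begin{proof}
Call the family of covectors pulled back from a single covector along $\pi_s$ an \emph{$s$-line}. Its points are modifications of one another. By Lemma \ref{l:line}, applied on smooth charts, $\Ss(\pi_s^!\pi_{s*}\cM)$ is a union of $s$-lines meeting $\Ss(\cM)$. This gives one inclusion. The lemma also shows that an $s$-line meeting $\Ss(\cM)$ lies in $\Ss(\cM)$ or in $\Ss(\pi_s^!\pi_{s*}\cM)$. Hence $\bigcup_\us\Ss(\cF_\us)$ contains every $s$-line that it meets.

The modification with $g=1$ lies in $\Ss(\cF_\emptyset)$. It remains to join it to any other modification by a chain of lines, which we do as in \cite{KL}. Choose a minimal gallery $\bI=\bI_0,\dots,\bI_n=g\bI g^{-1}$. It lies in an apartment, and an affine root that is positive on an alcove of the gallery is positive on one of its two ends. So $\Lie\bI_j\subset\Lie\bI_0+\Lie\bI_n$, and $\phi$ annihilates every $\Lie\bI_j$. The sum $\Lie\bI_j+\Lie\bI_{j+1}$ is the Lie algebra of a minimal parahoric, so consecutive modifications lie on a common line.

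For the last assertion, note that a nilpotent element of $\fl_J^*$ annihilates a Borel subalgebra.
\end{proof}

\subsection{Singular support and primitive ideals}

\subsubsection{}
Keep the notation of \S\ref{ss:proj}. Let $\cN_L\subset\fl$ be the nilpotent cone and $\mu:T^*\cB\to\cN_L$ the Springer map. Its fibres over an orbit $\OO$ have dimension $b(\OO)=\frac12(\dim\cN_L-\dim\OO)$. Let $S$ be a smooth affine scheme with ring of differential operators $\mathcal D_S$. We also write $\mu$ for the composite $T^*\cB\times T^*S\to\cN_L$.

Taking global sections identifies coherent D-modules $\cM$ on $\cB\times S$ with finitely generated $U_0\otimes\mathcal D_S$-modules $M$. Call $M\neq0$ \emph{prime} if all its nonzero submodules have the same annihilator $\fa\subset U_0$. The ideal $\fa$ is then prime. A nonzero submodule with maximal annihilator is prime, so every $M$ has a finite filtration with prime subquotients.

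\begin{thm}\label{t:prim}
Let $M$ be prime with annihilator $\fa$, and let $\overline\OO$ be the associated variety of $\fa$. Then $\mu(\Ss(\cM))$ is contained in $\overline\OO$ and meets $\OO$.
\end{thm}

When $S$ is a point, statements of this kind are known; see \cite{Los}. The proof below compares two rates of growth under translation, in the spirit of Joseph's Goldie rank polynomials \cite{Jan}.

\begin{proof}
The module $\cM$ is generated by $M$, so a good filtration on $M$ induces one on $\cM$ for which $\gr\cM$ is a quotient of $(\mu\times1)^*\gr M$. This gives the containment.

\emph{Step 1: multiplicities.} In this step $M$ is any nonzero finitely generated module. Let $\mathcal O(1)$ be the anticanonical bundle of $\cB$, and put $M_n=\Gamma(\cM(n))$ for $n\geq0$. The functor $M\mapsto M_n$ is exact, by the localization theorem.

Fix a good filtration on $\cM$, and filter $M_n$ by the $\Gamma(F_i\cM(n))$. Then $\gr M_n\subset\Gamma(\gr\cM(n))$, with equality for $n\gg0$ by Serre vanishing. So these filtrations are good, and $\gr M_n$ is supported in
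\[
\Sigma=(\mu\times1)(\Ss\cM)\subset\cN_L\times T^*S .
\]
Let $\fp$ be a generic point of the image of $\Sigma$ in $S$, and let $r$ be the dimension of the fibre $\Sigma_\fp$. Define
\[
\on{mult}(M_n)=\lim_{i\to\infty}i^{-r}\on{length}_{\mathcal O_{S,\fp}}(F_iM_n)_\fp .
\]
This limit is finite and does not depend on the good filtration. For $n\gg0$ it equals $\sum_\zeta c_\zeta\on{length}\Gamma(\gr\cM(n))_\zeta$. Here $\zeta$ runs over the generic points of the $r$-dimensional components of $\Sigma_\fp$, and the $c_\zeta>0$ do not depend on $n$.

Each $\zeta$ is a generic point of $\Sigma$, and lies over some orbit $\OO_\zeta$. The corresponding length is a Hilbert polynomial in $n$, whose degree is the dimension of the fibre of $\Ss(\cM)$ over $\zeta$. By Lemma \ref{l:coiso} below, this degree is $b(\OO_\zeta)$. Thus
\begin{equation}\label{eq:growth}
\on{mult}(M_n)\asymp n^{b'},\qquad b'=\max_\zeta b(\OO_\zeta).
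\end{equation}

\emph{Step 2: the translation bimodule.} Put $R=U_0/\fa$. This is a prime Noetherian ring, so it has a simple Artinian ring of fractions $Q$. Apply Step 1 to the left module $R$, with $S$ a point and the filtration by order. Here $\Sigma=\overline\OO$, so $\on{mult}(R)>0$ and $\on{mult}(R_n)=O(n^{b(\OO)})$.

The module $R_n$ carries a right $R$-action and a compatible $L$-action. Its filtration is $L$-stable. It is also good for the right action, since the left and right actions agree on $\gr R_n$. Exactness of $M\mapsto M_n$ shows that $R_n$ is flat over $R$ and that $M_n=R_n\otimes_RM$ for every $R$-module $M$.

Let $m-1$ be the largest rank of a free right submodule of $R_n$. Comparing filtrations gives $(m-1)\on{mult}(R)\leq\on{mult}(R_n)$, so $m=O(n^{b(\OO)})$. The module $R_n\otimes_RQ$ does not contain $Q^m$, so it embeds in $Q^m$. Clearing denominators on the left, we obtain a map of right modules
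\[
f:R_n\to R^m
\]
that becomes a split injection over $Q$. Since the filtration on $R_n$ is good, $f(F_aR_n)\subset(F_{a+c}R)^m$ for some $c$ and all $a$.

\emph{Step 3: generic translates are torsion free.} Return to the prime module $M$. View $\widetilde M=M\otimes k[L]$ as the space of regular maps $\varphi:L\to M$, and let $u\in R$ act by $(u\varphi)(g)=\Ad_g(u)\varphi(g)$. We claim that $\widetilde M\to Q\otimes_R\widetilde M$ is injective.

The kernel is stable under right translation by $L$. If it is nonzero, it contains a finite-dimensional $L$-stable subspace $V\neq0$. The annihilator $\fa'$ of $V$ in $R$ contains a regular element. It is an $L$-stable left ideal, hence a two-sided ideal. It kills $\varphi(g)$ for all $\varphi\in V$ and $g\in L$. So the elements of $M$ killed by $\fa'\neq0$ form a nonzero submodule, which contradicts primeness.

\emph{Step 4: comparison.} Since $R_n$ is flat, $R_n\otimes_R\widetilde M$ embeds in $R_n\otimes_RQ\otimes_R\widetilde M$. Hence $f\otimes1:R_n\otimes_R\widetilde M\to\widetilde M^m$ is injective. Identify its source with $M_n\otimes k[L]$ by sending $\beta\otimes\varphi$ to the map $g\mapsto g(\beta)\otimes\varphi(g)$. We obtain a $k[S\times L]$-linear injection
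\[
M_n\otimes k[L]\hookrightarrow M^m\otimes k[L],
\]
whose value at $g$ sends $\beta\otimes v$ to $\Ad_g\big(f(g^{-1}\beta)\big)v$.

Give $M_n=R_n\otimes_RM$ the tensor product filtration, which is good. The injection raises filtration degrees by at most $c$. Localize at the generic point of $\overline{\{\fp\}}\times L$ and take lengths. This gives
\[
\on{mult}(M_n)\leq m\cdot\on{mult}(M)=O(n^{b(\OO)}).
\]
By \eqref{eq:growth}, $b(\OO_\zeta)\leq b(\OO)$ for each $\zeta$. Since $\OO_\zeta\subset\overline\OO$, this forces $\OO_\zeta=\OO$.
\end{proof}

\begin{lem}\label{l:coiso}
Let $\Lambda\subset T^*\cB\times T^*S$ be irreducible and coisotropic, with generic point lying over the orbit $\OO'$. Then the generic fibre of $(\mu\times1)|_\Lambda$ has dimension $b(\OO')$.
\end{lem}

\begin{proof}
The upper bound is clear. Let $V\subset T^*\cB$ be the closure of the $L$-saturation of the projection of $\Lambda$. Then $\dim V\leq\dim\OO'+b(\OO')$, so $V$ has codimension at least $b(\OO')$. The singular locus of $V$ is $L$-stable, so $p_1$ is a smooth point of $V$ for general $p=(p_1,p_2)\in\Lambda$. Taking symplectic orthogonals, we get
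\[
(T_{p_1}V)^\perp\oplus0\subset(T_p\Lambda)^\perp\subset T_p\Lambda,\qquad
(T_{p_1}V)^\perp\subset(\fl\cdot p_1)^\perp=\ker d\mu .
\]
So the differential of $(\mu\times1)|_\Lambda$ at $p$ has kernel of dimension at least $b(\OO')$. Conclude by generic smoothness.
\end{proof}

\begin{cor}\label{c:prim}
Let $\cM\in D(\Bun^\bI)$.
\begin{enumerate}
\item[(a)] If $w\in W_J$ and $\theta_w\cM\neq0$, then $\mu_J(\xi)\geq\OO_w$ for some $\xi\in\Ss(\cM)$.
\item[(b)] If $\xi\in\Ss(\cM)$, then $\mu_J(\xi)\leq\OO_w$ for some $w\in W_J$ with $\theta_w\cM\neq0$.
\end{enumerate}
\end{cor}

\begin{proof}
Pull back to affine charts $S\to\Bun^{\bP_J}$ over which the $L_J$-torsor $\Bun^{\bP_J^+}$ is trivial. Then $\cM$ becomes an object of $D(\cB\times S)$, the map $\mu_J$ becomes $\mu$, and $\theta_w$ becomes the usual projective functor on global sections. This functor is t-exact and continuous. So both claims reduce to the case of a prime module $M$. By (C4), its annihilator $\fa$ is that of some $L(y)$.

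Whether $\theta_w$ kills a $U_0$-module depends only on the annihilator $\fa$ of the module. Indeed, the module is a quotient of a sum of copies of $U_0/\fa$, and $U_0/\fa$ embeds in a product of copies of the module. On $U_0$-modules, $\theta_w$ is a summand of some $V\otimes-$, so it is exact and preserves sums and products.

Thus $\theta_wM\neq0$ if and only if $\theta_wL(y)\neq0$. By Theorem \ref{t:prim}, $\OO_y$ is the largest orbit met by $\mu(\Ss(\cM))$. Both claims now follow from (C4) and (C1).
\end{proof}

\subsection{Proof of Theorem A}
We prove a sharper statement, in which the type of the parahoric is fixed.

\begin{thm}\label{t:sharp}
Let $\OO\subset\fl_J$ be a nilpotent orbit and $\cO=d(\bP_J,\OO)$. Then $\cF$ fails to be $\overline{\cO}$-anti-tempered if and only if some Higgs field in $\Ss(\cF)$ has a residue of type $J$ whose orbit is $\geq\OO$.
\end{thm}

\begin{proof}
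Write $\OO^{\rm sp}=\OO_w$, so that $\cO=\cO_w$. If $\cF$ is not $\overline{\cO}$-anti-tempered, then $\theta_w\cF_\us\neq0$ for some $\us$, by Proposition \ref{p:key}. Corollary \ref{c:prim}(a) gives $\xi\in\Ss(\cF_\us)$ with $\mu_J(\xi)\geq\OO_w\geq\OO$. By Proposition \ref{p:sat}, $\mu_J(\xi)$ is a residue of a Higgs field in $\Ss(\cF)$.

Conversely, suppose there is such a residue. Proposition \ref{p:sat} gives $\xi\in\Ss(\cF_\us)$ with $\mu_J(\xi)\geq\OO$. Corollary \ref{c:prim}(b) gives $w'\in W_J$ with $\theta_{w'}\cF_\us\neq0$ and $\OO_{w'}\geq\OO$. By Proposition \ref{p:key}, $\cF$ is not $\overline{\cO}_{w'}$-anti-tempered. Finally $\cO_{w'}\leq\cO$, because $d(\bP_J,-)$ reverses the order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Suppose a Higgs field in $\Ss(\cF)$ has a residue with $d(\bP,e)\subset Z$. Theorem \ref{t:sharp}, applied to the orbit of $e$, shows that $\cF$ is not $Z$-anti-tempered.

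Conversely, suppose $\cF$ is not $Z$-anti-tempered. By Lemma \ref{l:gen}, it is not $\overline{\cO}$-anti-tempered for some orbit $\cO\subset Z$. By (C2), $\cO=d(\bP_J,\OO)$ for some $J$ and $\OO$. Theorem \ref{t:sharp} gives a residue $(\bP,e)$ of type $J$ whose orbit is $\geq\OO$, and then $d(\bP,e)\leq\cO$.
\end{proof}

\subsection{Proof of Theorem B}

\subsubsection{}
For a nilpotent orbit $\OO\subset\fg$ with $\mathfrak{sl}_2$-triple $(e,h,f)$, put $\fg_\OO=G\cdot(e+\fg^f)$. We regard $h$ as a cocharacter. The map $G\times(e+\fg^f)\to\fg$ is smooth. The action $v\mapsto c^2\Ad(h(c)^{-1})v$ of $\mathbb G_m$ preserves the slice $e+\fg^f$ and contracts it to $e$. It follows that $\fg_\OO$ is open and conical, and that $\xi\in\fg_\OO$ if and only if $\OO\subset\overline{G\cdot k\xi}$.

Hence $\widetilde Y$ is the complement of $\bigcup_{\OO\not\subset Y}\fg_\OO$. By Lemma \ref{l:gen}, Theorem \ref{t:B} follows from the next statement.

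\begin{prop}\label{p:B}
An object $\cF$ fails to be $\overline{d(\OO)}$-anti-tempered if and only if some Higgs field in $\Ss(\cF)$ takes a value in $\fg_\OO$.
\end{prop}

\begin{proof}
Suppose $\cF$ is not $\overline{d(\OO)}$-anti-tempered, and apply Theorem \ref{t:sharp} with $\bP_J=G(O)$. Some $\phi$ in $\Ss(\cF)$ is then $G(K)$-conjugate to $\gamma\,dt/t$, with $\gamma\in\fg(O)$ and $\gamma(0)\in\fg_\OO$. Since $\fg_\OO$ is open, conical and invariant, $\phi$ takes values in $\fg_\OO$ at general points of $X$.

Conversely, suppose that $\phi$ in $\Ss(\cF)$ takes a value in $\fg_\OO$. By Lemma \ref{l:point} we may assume this happens at $x$. By smoothness and Hensel's lemma, we can choose the trivialization on the disc so that $\phi=(e+\gamma_1)\,dt$ with $\gamma_1\in\fg^f\otimes O$. In the notation of \S\ref{ss:MP}, take $y=-h/2$ and $m=2$. The weights of $h$ on $\fg^f$ are nonpositive, so
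\[
\gamma_y=e+\tau^2\Ad(h(\tau)^{-1})\gamma_1\in e+\tau^2\fg[[\tau]].
\]
Thus $(\bP_y,e)$ is a residue of $\phi$, with $s=h(-1)$.

In the adjoint group, take a minimal Levi subgroup whose Lie algebra contains the triple. There $e$ is distinguished, hence even, so $s$ is central in this Levi subgroup. That centre is connected and centralizes $e$. So $s$ has trivial class in $A(\OO)$, and $d(\bP_y,e)=d(\OO)$ by (C3). Now apply Theorem \ref{t:A}.
\end{proof}

\subsection{Proof of Theorem C}

\begin{lem}\label{l:mono}
Let $\phi$ be a nilpotent Higgs field.
\begin{enumerate}
\item[(a)] Every residue $(\bP,e)$ of $\phi$ satisfies $G\cdot e\leq\OO_\phi$. If equality holds, then $d(\bP,e)=d_S(\OO_\phi,C_x(\phi))$.
\item[(b)] There is a residue for which equality holds.
\end{enumerate}
\end{lem}

\begin{proof}
We use the adjoint group and the notation of \S\ref{ss:MP}.

(a) We may assume $\bP=\bP_y$. Then $\gamma_y$ is an arc with generic point in $\OO_\phi$ and closed point $e$, which gives the inequality. If $e\in\OO_\phi$, the arc lifts to the $A(\OO_\phi)$-cover. The relation $\gamma_y(\zeta\tau)=\Ad(s)\gamma_y(\tau)$ then shows that the monodromy of $\gamma$ is the class of $s^{-1}$.

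(b) Pick $e\in\OO_\phi$ and an element $s$ of finite order centralizing $e$, such that $s^{-1}$ has class $C_x(\phi)$. Write $s=(my)(\zeta)$. Then $\gamma'=\Ad((my)(\tau))^{-1}e$ lies in $\OO_\phi(K)$, and $\gamma'dt/t$ has the residue $(\bP_y,e)$. By (a), $\gamma'$ has the same monodromy as $\gamma$. By Steinberg's theorem, $H^1(K,-)$ vanishes on connected linear groups, so the $G_{\rm ad}(K)$-orbits in $\OO_\phi(K)$ are classified by their monodromy. Hence $\gamma$ is conjugate to $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
If $d_S(\OO_\phi,C_x(\phi))\subset Z$ for some $\phi$ in $\Ss(\cF)$, then $\cF$ is not $Z$-anti-tempered, by Lemma \ref{l:mono} and Theorem \ref{t:A}. For the converse, suppose that $\cF$ is not $Z$-anti-tempered.

\emph{Step 1.} Choose a minimal orbit $\cO\subset Z$ such that $\cF$ is not $\overline{\cO}$-anti-tempered. Let $Z'$ be the union of the orbits that are not $\geq\cO$, and put $\cF'=E_{Z'}\star\cF$. This object is $Z'$-anti-tempered.

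The intersection $Z'\cap\overline{\cO}$ is the boundary of $\cO$. By minimality and Lemma \ref{l:gen}, $A\star\mathbf 1_{Z'}\star\cF=0$ for all $A\in\Sph_{\overline{\cO}}$. Hence $A\star\cF'=A\star\cF$, and $\cF'$ is not $\overline{\cO}$-anti-tempered.

The centre of $\check G$ acts trivially on $E_{Z'}$, so $E_{Z'}$ is supported on $\Gr^\circ$. Therefore the pullback of $\cF'$ to $\Bun^{\bI^+}$ lies in the category generated by the $\cF_\us$. By Proposition \ref{p:sat}, every Higgs bundle in $\Ss(\cF')$ agrees on $X-x$ with one in $\Ss(\cF)$. This does not change $\OO_\phi$ or $C_x(\phi)$, so it suffices to find a suitable $\phi$ in $\Ss(\cF')$.

\emph{Step 2.} By (C3), there are $J$ and an orbit $\OO_J\subset\fl_J$ with $d(\bP_J,\OO_J)=\cO$ and $G\cdot\OO_J=d(\cO)$. Theorem \ref{t:sharp} gives $\phi$ in $\Ss(\cF')$ with a residue $(\bP,e)$ of type $J$ whose orbit is $\geq\OO_J$. Thus
\[
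d(\bP,e)\leq\cO\qquad\text{and}\qquad d(\cO)\leq G\cdot e\leq\OO_\phi .
\]
By Proposition \ref{p:B}, $\cF'$ is not $\overline{d(\OO_\phi)}$-anti-tempered. Since it is $Z'$-anti-tempered, $d(\OO_\phi)\geq\cO$, that is, $\OO_\phi\leq d(\cO)$. So $G\cdot e=\OO_\phi$, and Lemma \ref{l:mono}(a) gives $d_S(\OO_\phi,C_x(\phi))=d(\bP,e)\subset Z$.
\end{proof}

\subsection{Proof of Corollary D}
Part (a) is immediate from Theorem \ref{t:A}.

For (b), note that $\OO\not\subset Y$ implies $\OO^{\rm sp}\not\subset Y$, and that $d(\OO)=d(\OO^{\rm sp})$. So $Z(Y)$ depends only on the special orbits in $Y$. By Theorem \ref{t:B}, the continuous inclusion of $D_{\widetilde Y}(\Bun_G)$ has the left adjoint $E_{Z(Y)}\star-$. This adjoint sends compact generators of $D(\Bun_G)$, which exist by \cite{DG}, to compact generators.

For (c), apply Theorem \ref{t:B} to $G\times H$ and $Y\times Y'$. We have $\widetilde{Y\times Y'}=\widetilde Y\times\widetilde{Y'}$ and
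\[
Z(Y\times Y')=\big(Z(Y)\times\check\cN_H\big)\cup\big(\check\cN_G\times Z(Y')\big).
\]
Inside $D(\Bun_G\times\Bun_H)=D(\Bun_G)\otimes D(\Bun_H)$, the target of $\boxtimes$ is therefore the common kernel of $\mathbf 1_{Z(Y)}\otimes\on{id}$ and $\on{id}\otimes\mathbf 1_{Z(Y')}$. This is the image of the localization functor $E_{Z(Y)}\otimes E_{Z(Y')}$, which is the tensor product of the images of its two factors. \qed

\begin{thebibliography}{AGKRRV}

\bibitem[Ach]{Ach} P. Achar, \emph{An order-reversing duality map for conjugacy classes in Lusztig's canonical quotient}, Transform. Groups 8 (2003).

\bibitem[AG]{AG} D. Arinkin, D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

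\bibitem[ABG]{ABG} S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

\bibitem[BM]{BM} D. Barbasch, A. Moy, \emph{Local character expansions}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).

\bibitem[BV]{BV} D. Barbasch, D. Vogan, \emph{Unipotent representations of complex semisimple groups}, Ann. of Math. 121 (1985).

\bibitem[BeG]{BeG} A. Beilinson, V. Ginzburg, \emph{Wall-crossing functors and $\mathcal D$-modules}, Represent. Theory 3 (1999).

\bibitem[BIK]{BIK} D. Benson, S. Iyengar, H. Krause, \emph{Stratifying modular representations of finite groups}, Ann. of Math. 174 (2011).

\bibitem[Ber1]{Ber17} D. Beraldo, \emph{Loop group actions on categories and Whittaker invariants}, Adv. Math. 322 (2017).

\bibitem[Ber2]{Ber} D. Beraldo, \emph{On the geometric Ramanujan conjecture}, arXiv:2103.17211.

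\bibitem[BG]{BG} J. Bernstein, S. Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).

\bibitem[Bez1]{Bez06} R. Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).

\bibitem[Bez2]{Bez09} R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[BF]{BF} R. Bezrukavnikov, M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[CMO]{CMO} D. Ciubotaru, L. Mason-Brown, E. Okada, \emph{Some unipotent Arthur packets for reductive $p$-adic groups}, arXiv:2210.00251.

\bibitem[DF]{DF} G. Dhillon, J. F\ae rgeman, \emph{Singular support for $G$-categories}, arXiv:2410.18360.

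\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

\bibitem[F]{F} J. F\ae rgeman, \emph{Quasi-tempered automorphic D-modules}, arXiv preprint, October 2022.

\bibitem[FR1]{FR1} J. F\ae rgeman, S. Raskin, \emph{The Arinkin--Gaitsgory temperedness conjecture}, arXiv:2108.02719.

\bibitem[FR2]{FR2} J. F\ae rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Gab]{Gab} O. Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981).

\bibitem[GLC]{GLC} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}, arXiv preprints, 2024.

\bibitem[GLR]{GLR} D. Gaitsgory, V. Lafforgue, S. Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

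\bibitem[Ge]{Geck} M. Geck, \emph{On the Kazhdan--Lusztig order on cells and families}, Comment. Math. Helv. 87 (2012).

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem[Jos]{Jos} A. Joseph, \emph{On the associated variety of a primitive ideal}, J. Algebra 93 (1985).

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).

\bibitem[Los]{Los} I. Losev, \emph{Bernstein inequality and holonomic modules}, Adv. Math. 308 (2017).

\bibitem[Lus]{Lus} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

\bibitem[LX]{LX} G. Lusztig, N. Xi, \emph{Canonical left cells in affine Weyl groups}, Adv. Math. 72 (1988).

\bibitem[Lys]{Lys} S. Lysenko, \emph{Fourier coefficients and a filtration on $\on{Shv}(\Bun_G)$}, arXiv:2208.13500.

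\bibitem[Ok]{Ok} E. Okada, \emph{The wavefront set over a maximal unramified field extension}, arXiv:2107.10591.

\bibitem[Ost]{Ost} V. Ostrik, \emph{Tensor ideals in the category of tilting modules}, Transform. Groups 2 (1997).

\bibitem[Soe]{Soe} W. Soergel, \emph{Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory 2 (1998).

\bibitem[Som]{Som} E. Sommers, \emph{Lusztig's canonical quotient and generalized duality}, J. Algebra 243 (2001).

\bibitem[Yun]{Yun} Z. Yun, \emph{Weights of mixed tilting sheaves and geometric Ringel duality}, Selecta Math. 14 (2009).

\end{thebibliography}

\end{document}
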